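\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
{\theorembodyfont{\rmfamily}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
}

\newcommand{\qed}{\hfill \mbox{\raggedright \rule{.07in}{.1in}}}
\newenvironment{proof}{\vspace{1ex}\noindent{\bf Proof}\hspace{0.5em}}{\hfill\qed\vspace{1ex}}
\newenvironment{pfof}[1]{\vspace{1ex}\noindent{\bf Proof of #1}\hspace{0.5em}}{\hfill\qed\vspace{1ex}}

\newcommand{\var}{\operatorname{var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}

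\title{Lyapunov Exponents, Young Towers and Optimal Mixing Rates for Interval Maps with Critical Points and Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study piecewise smooth interval maps with critical points, discontinuities and singularities of arbitrary orders. Nothing is assumed about the orbits of these points or about recurrence to them. We prove that almost every point with positive upper Lyapunov exponent lies in the basin of one of finitely many absolutely continuous invariant probability measures. For such a measure, if mixing, and for every $\beta>0$, three properties are shown to be equivalent: the points of some interval that have failed to expand by time $n$ have measure $O(n^{-\beta})$; there is a Young tower with tails $O(n^{-\beta-1})$; the weak Bernoulli coefficients are $O(n^{-\beta})$. Each gives decay of correlations at the optimal rate. For nonuniformly expanding local diffeomorphisms in any dimension, we prove the converse to Young's theorem on polynomial decay of correlations with no loss in the exponent.
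\end{abstract}

\section{Introduction and statement of results}

Two questions run through the theory of nonuniformly expanding maps. Does exponential growth of the derivative along typical orbits force the existence of an absolutely continuous invariant probability measure (acip)? And what determines the rate at which this measure mixes? For interval maps with critical points and singularities, Ara\'ujo, Luzzatto \& Viana~\cite{ALV09} and Luzzatto \& Melbourne~\cite{LM13} gave sufficient conditions in terms of the growth and recurrence of the critical orbits. Here we drop all of their dynamical hypotheses and give conditions that are necessary and sufficient.

The general theory based on typical orbits~\cite{ABV00,ALP04,ALP05,Gouezel06} has two limitations. It assumes that typical orbits approach the critical/singular set slowly. It also loses a power of $n$: if the points that behave badly up to time $n$ have measure $O(n^{-\beta})$, it bounds correlations only by $O(n^{-\beta+1})$. We remove both limitations for interval maps, and we remove the second for local diffeomorphisms in every dimension.

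The maps are defined in \S\ref{subsec:defs}. Results on invariant measures are in \S\ref{subsec:acip} and results on mixing rates are in \S\ref{subsec:decay}. The method is outlined in \S\ref{subsec:strategy}.

\subsection{Interval maps with critical points and singularities}
\label{subsec:defs}

Let $I=[0,1]$, with Lebesgue measure $m$. Let $\cC\subset I$ be a finite set containing $0$ and $1$, and put $d(x)=\dist(x,\cC)$. We consider maps $f:I\to I$ that are $C^2$ with nonvanishing derivative on $I\setminus\cC$, and we make a single assumption.

\begin{description}
\item[(A1) Finite orders.]
\emph{Each side $c^\pm$ of each point of $\cC$ has an order $\ell=\ell(c^\pm)>0$: on a one-sided neighbourhood of $c$,}
\[
C^{-1}d(x)^{\ell-1}\le |f'(x)|\le Cd(x)^{\ell-1},\qquad |f''(x)|\le Cd(x)^{\ell-2}.
\]
\end{description}

We speak of a critical point if $\ell>1$ and of a singularity if $\ell<1$. The map may be discontinuous at $\cC$. Our condition is slightly weaker than (A1) in~\cite{LM13}, and it allows $\ell=1$. It covers nonflat multimodal maps, expanding and contracting Lorenz maps, cusp maps and the intermittent maps of~\cite{LSV99}.

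We ignore the countably many points whose orbits meet $\cC$. The \emph{laps} of $f^n$ are the components of $I\setminus\bigcup_{j<n}f^{-j}\cC$. They form a finite partition $\cP_n$, and $Z_n(x)$ is the lap containing $x$.

In the next definition, the phase space $X$ is either $I$ or a compact Riemannian manifold with volume $m$.

\begin{defn} \label{def-scheme}
A \emph{Markov scheme} for $f:X\to X$ consists of finitely many disjoint connected open sets, the \emph{cells}, and countably many disjoint open sets, the \emph{branches}. Each branch $a$ lies in a cell and has a return time $R(a)\ge1$ such that $F=f^{R(a)}$ maps $a$ diffeomorphically onto a cell. There are constants $C,\eta>0$ such that, for all $x,y\in a$,
\begin{description}
\item[(M1)] $\dist(Fx,Fy)\ge2\dist(x,y)$;
\item[(M2)] $\dist(f^jx,f^jy)\le C\dist(Fx,Fy)$ for $0\le j\le R(a)$;
\item[(M3)] $\bigl|\log|\det DF(x)|-\log|\det DF(y)|\bigr|\le C\dist(Fx,Fy)^\eta$.
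\end{description}
When $X=I$, we also require that $a$ lies in a lap of $f^{R(a)}$. We set $R=\infty$ outside the branches. A \emph{Young scheme} is a Markov scheme with a single cell $Y$, its \emph{base}, such that $\int_YR\,dm<\infty$.
\end{defn}

For a Young scheme, $F$ preserves an ergodic probability measure $\nu$ on $Y$ whose density is H\"older and bounded away from $0$ and $\infty$. With $\bar R=\int R\,d\nu$,
\begin{equation} \label{eq-mu}
\mu=\bar R^{-1}\sum_{j\ge0}f^j_*(\nu|_{\{R>j\}})
\end{equation}
is an ergodic acip for $f$; see~\cite{Young99}. We say that $\mu$ \emph{has} this Young scheme. Note that $m\le C\mu$ on $Y$. In particular, almost every point of $Y$ lies in the basin of $\mu$, the set of points whose empirical measures converge to $\mu$.

\subsection{Statement of results: Invariant measures}
\label{subsec:acip}

Write $\chi^+(x)=\limsup_{n\to\infty}\frac1n\log|(f^n)'(x)|$, and let $h(\mu)$ denote entropy.

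\begin{thm} \label{thm-acip}
Suppose that $f:I\to I$ satisfies (A1). Then $f$ has at most $\#\cC-2$ ergodic acips $\mu_i$ of positive entropy, and each of them has a Young scheme. For Lebesgue almost every $x$, either $\chi^+(x)\le0$, or $x$ lies in the basin of some $\mu_i$ and $\chi^+(x)=h(\mu_i)$.

In particular, $f$ has an ergodic acip of positive entropy if and only if $\chi^+>0$ on a set of positive Lebesgue measure.
\end{thm}

\begin{rmk}
(1) Viana~\cite{Viana98} conjectured that nonzero Lyapunov exponents almost everywhere imply the existence of a physical measure. Theorem~\ref{thm-acip} proves the expanding case of this statement for maps satisfying (A1). For multimodal maps with negative Schwarzian derivative it is due to Keller~\cite{Keller90}. His proof rests on the Koebe principle, which is unavailable here because $x^\ell$ has positive Schwarzian derivative for $\ell<1$. Smooth interval maps are treated by Delplanque~\cite{Delplanque}, building on Burguet~\cite{Burguet24}. To our knowledge, the earlier results of this type that allow singularities~\cite{ABV00,ALP04,Pinheiro06} all assume slow recurrence to $\cC$.

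\noindent(2) We neither assume nor assert that $\log|f'|$ is $\mu_i$-integrable, which is why the upper exponent appears. Given an acip with a positive finite exponent, Dobbs~\cite{Dobbs14} constructed Markov induced maps in a related setting.

\noindent(3) The induced maps of~\cite{ALV09,LM13} are uniformly expanding with integrable return time, but are not Markov. By Theorem~\ref{thm-acip}, the resulting ergodic acips have Young schemes all the same.
\end{rmk}

The quantitative version involves the set of points that have not yet expanded at time $n$:
\[
\Gamma_n(\lambda)=\{x\in I:\ |(f^j)'(x)|\le e^{\lambda n}\ \text{for all } 0\le j\le n\}.
\]

\begin{thm} \label{thm-tail}
Suppose that $f:I\to I$ satisfies (A1), and that $m(U\cap\Gamma_n(\lambda))\to0$ for some interval $U$ and some $\lambda>0$. Then almost every point of $U$ lies in the basin of some $\mu_i$. Each $\mu_i$ whose basin meets $U$ in positive measure has a Young scheme such that, for some $C,c>0$ and all $n\ge1$,
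\[
m(y\in Y:R(y)>n)\le \frac Cn\,m(U\cap\Gamma_n(\lambda))+Ce^{-cn}.
\]
\end{thm}

From now on we write $m(R>n)$ for the left-hand side. The factor $1/n$ is the power that is lost in~\cite{ALP04,ALP05,Gouezel06}.

\begin{cor} \label{cor-CLT}
In the situation of Theorem~\ref{thm-tail}, let $\phi:I\to\mathbb R$ be H\"older with $\int\phi\,d\mu_i=0$. If $\sum_nm(U\cap\Gamma_n(\lambda))<\infty$, then $\phi$ satisfies the central limit theorem. If $m(U\cap\Gamma_n(\lambda))=O(n^{-\beta})$ with $\beta>1$, then $\phi$ satisfies the almost sure invariance principle with error $o(n^\gamma)$ for every $\gamma>1/(\beta+1)$.
\end{cor}

\begin{proof}
In the first case $R\in L^2$, which suffices for the central limit theorem~\cite[Section~2]{MN05}. In the second case $R\in L^p$ for all $p<\beta+1$, and $R\in L^p$ with $p>2$ gives the error $o(n^{1/p})$ by~\cite{CDKM20}.
\end{proof}

\subsection{Statement of results: Decay of correlations}
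\label{subsec:decay}

For an invariant probability measure $\mu$, put $\rho_{v,w}(n)=\int v\;w\circ f^n\,d\mu-\int v\,d\mu\int w\,d\mu$. The \emph{weak Bernoulli} (or absolute regularity) coefficients of the partition into laps are
\[
b(n)=\sup_{k\ge1}\sum_{Z\in\cP_k}\bigl\|f_*^{k+n}(\mu|_Z)-\mu(Z)\mu\bigr\|,
\]
where $\|\cdot\|$ is the total variation norm.

\begin{thm} \label{thm-decay}
Suppose that $f:I\to I$ satisfies (A1) and that $\mu$ is a mixing acip of positive entropy. For every $\beta>0$, the following are equivalent.
\begin{itemize}
\item[(a)] There exist $\lambda>0$ and an interval $U$, meeting the basin of $\mu$ in positive measure, such that $m(U\cap\Gamma_n(\lambda))=O(n^{-\beta})$.
\item[(b)] The measure $\mu$ has a Young scheme with $m(R>n)=O(n^{-\beta-1})$.
\item[(c)] $b(n)=O(n^{-\beta})$.
\end{itemize}
They imply the following property, and also its analogue for $v$ of bounded variation.
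\begin{itemize}
\item[(d)] For each H\"older $v$ there exists $C_v$ such that $|\rho_{v,w}(n)|\le C_v|w|_\infty n^{-\beta}$ for all $w\in L^\infty$, $n\ge1$.
\end{itemize}
If $f$ has no critical points, then (d) is equivalent to (a)--(c).

Now let $0<\theta\le1$, and replace each of the rates above by $e^{-cn^\theta}$ for some $c>0$. Then (a) and (b) remain equivalent, and they imply (c), (d) and the analogue of (d) for bounded variation.
\end{thm}

\begin{rmk}
(1) The exponents are optimal. For each $\beta>0$, one of the intermittent maps of~\cite{LSV99} satisfies (b) and has correlations of exact order $n^{-\beta}$; see~\cite{Sarig02,Gouezel04}.

\noindent(2) For smooth interval maps, exponential mixing has been characterised in several ways~\cite{NS98,Rivera20}. For slower rates, the results of~\cite{BLS03,LM13,RS14} give sufficient conditions along the critical orbits.

\noindent(3) We do not know whether (d) implies (b) when there are critical points.
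\end{rmk}

Our last result holds in any dimension. For a local diffeomorphism $f$, put $\psi(x)=-\log\|Df(x)^{-1}\|$ and $S_n=\sum_{j<n}\psi\circ f^j$.

\begin{thm} \label{thm-manifold}
Let $f$ be a $C^{1+\eta}$ local diffeomorphism of a compact manifold $X$ without boundary, and let $\beta>0$.
\begin{itemize}
\item[(a)] Suppose that $m(S_n\le\lambda n)=O(n^{-\beta})$ for some $\lambda>0$. Then almost every point lies in the basin of one of finitely many ergodic acips, each of which has a Young scheme with $m(R>n)=O(n^{-\beta-1})$.
\item[(b)] Let $\mu$ be a mixing acip whose Lyapunov exponents are all positive. Then property (d) of Theorem~\ref{thm-decay} holds if and only if $\mu$ has a Young scheme with $m(R>n)=O(n^{-\beta-1})$.
\end{itemize}
\end{thm}

\begin{rmk}
The ``if'' part of (b) is Young's theorem~\cite{Young99}. The converse problem was taken up by Alves {\em et al.}~\cite{AFLV11}, who obtained tails $O(n^{-\beta+1})$ from (d). Maximal large deviation estimates improve this to $O(n^{-\beta})$; see~\cite{BS23} and the recent account of Alves, Matias \& Melbourne~\cite{AMM26}. Theorem~\ref{thm-manifold} closes the remaining gap, and it applies also when $\beta\le1$.
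\end{rmk}

\subsection{Strategy of the proofs}
\label{subsec:strategy}

The usual approach assumes expansion and slow recurrence and then builds an induced map. We reverse the order. Given $\lambda>0$ and \emph{any} map satisfying (A1), we build a Markov scheme that is \emph{prompt}: up to an error with exponential tails, an orbit cannot expand faster than $e^{\lambda n}$ without making a return.

The construction chops intervals as they grow, as in the growth lemmas of Chernov~\cite{Chernov99} and in~\cite{BLS03,Eslami22}. Distortion is measured by a sum used by Tsujii~\cite{Tsujii93} and Shen~\cite{Shen13}. The main point is that following a short interval for $M$ iterates has a cost that is only polynomial in $M$, however close the interval comes to $\cC$. This plays the part that Yomdin theory plays in~\cite{Burguet24}.

The factor $1/n$ comes from a counting argument in the spirit of Kac's formula. For a prompt scheme, a single excursion longer than $n$, among the first $\epsilon n$ returns, already prevents expansion up to time $n$. These $\epsilon n$ events are disjoint.

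Section~\ref{sec-back} collects elementary estimates. The scheme is constructed in Section~\ref{sec-induce}, and Section~\ref{sec-return} studies prompt schemes in general. Theorems~\ref{thm-acip} and~\ref{thm-tail} are proved in Section~\ref{sec-orig}, Theorem~\ref{thm-decay} in Section~\ref{sec-decay}, and Theorem~\ref{thm-manifold} in Section~\ref{sec-manifold}. Unnumbered constants $C,c>0$ may change from line to line.

\section{Background on laps and distortion}
\label{sec-back}

By (A1), there exists $K$ such that $|f''/f'|\le K/d$ on $I\setminus\cC$. For an interval $J$ contained in a lap of $f^n$, define
\[
A_n(x)=\sum_{j=0}^{n-1}\frac{|(f^j)'(x)|}{d(f^jx)},\qquad
\kappa_n(J)=\int_JA_n\,dm=\sum_{j=0}^{n-1}\int_{f^jJ}\frac{dy}{d(y)}.
\]
Put $D=e^{K+1}$.

\begin{lemma} \label{lem-dist}
Let $n\ge1$.
\begin{itemize}
\item[(a)] If $\kappa_n(J)\le1$, then each of the functions $A_n$ and $|(f^j)'|$, $0\le j\le n$, varies on $J$ by a factor at most $D$ and is at most $D/|J|$.
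\item[(b)] $|Z_n(x)|\ge1/(DA_n(x))$ for all $x$.
\end{itemize}
\end{lemma}

\begin{proof}
By the chain rule,
\begin{equation} \label{eq-nonlin}
\bigl|(\log|(f^j)'|)'\bigr|\le KA_n\quad(j\le n),\qquad
\bigl|(\log d\circ f^j)'\bigr|\le A_n\quad(j<n).
\end{equation}
Integrating over $J$ gives the first claim in (a). The second follows because each function has integral at most $1$ over $J$.

An endpoint of $Z_n(x)$ is sent to $\cC$ by some $f^j$ with $j<n$, so $\kappa_n(Z_n(x))=\infty$. Hence $x$ lies in an interval $J\subset Z_n(x)$ with $\kappa_n(J)=1$. By (a), $1\le DA_n(x)|J|$.
\end{proof}

\begin{lemma} \label{lem-laps}
\begin{itemize}
\item[(a)] For $m$-almost every $x$, $|(f^n)'(x)|\,|Z_n(x)|\le n^2$ for all large $n$.
\item[(b)] If $\mu$ is an ergodic acip, then $-\frac1n\log\mu(Z_n(x))$ and $-\frac1n\log|Z_n(x)|$ converge to $h(\mu)$ for $\mu$-almost every $x$.
\end{itemize}
\end{lemma}

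\begin{proof}
We have $\int|(f^n)'(x)|\,|Z_n(x)|\,dx=\sum_{Z\in\cP_n}|Z|\,|f^nZ|\le1$. Markov's inequality and the Borel--Cantelli lemma give (a).

Let $\cQ$ be a finite partition into intervals. By monotonicity, a lap of $f^n$ meets at most $n\#\cQ$ elements of $\bigvee_{j<n}f^{-j}\cQ$. Hence $h(\mu,\cQ)\le h(\mu,\cP_1)$, and so $h(\mu)=h(\mu,\cP_1)$. The first limit in (b) is now the Shannon--McMillan--Breiman theorem. The second follows, since the martingale $\mu(Z_n(x))/|Z_n(x)|$ has a finite positive limit $\mu$-almost everywhere.
\end{proof}

Let $\cD=\{x:\inf_n|Z_n(x)|>0\}$. Then $x\in\cD$ if and only if $fx\in\cD$. By Lemma~\ref{lem-laps}(a), $\chi^+\le0$ almost everywhere on $\cD$. Define
\begin{equation} \label{eq-g}
g_n=\log\bigl(A_n+|(f^n)'|\bigr)\ \text{ on } I\setminus\cD,\qquad g_n=0\ \text{ on }\cD.
\end{equation}
We have $g_n\ge0$ and $A_{n+k}=A_n+|(f^n)'|\,A_k\circ f^n$. It follows that the sequence $g_n$ is \emph{subadditive}: $g_{n+k}\le g_n+g_k\circ f^n$. For $x\notin\cD$ and $n\ge1$,
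\begin{equation} \label{eq-gbound}
e^{g_n(x)}\ge\max_{j\le n}|(f^j)'(x)|,\qquad e^{g_n(x)}\ge\frac1{D|Z_n(x)|}.
\end{equation}

\begin{defn} \label{def-prompt}
Let $g_n$ be any subadditive sequence of measurable functions on $X$ with $g_0=0$, and let $\lambda>0$. A Markov scheme is \emph{$\lambda$-prompt} for $g$ if there is a function $\xi\ge0$ on the union of the cells, constant on each branch, such that $m(\xi>t)\le Ce^{-ct}$ for all $t>0$ and, almost everywhere,
\[
g_n(x)\le\lambda n+\xi(x)\quad\text{for all integers } 0\le n\le R(x).
\]
\end{defn}

\section{Construction of the induced map}
\label{sec-induce}

Throughout this section, $f$ satisfies (A1) and $g$ is given by~\eqref{eq-g}.

\begin{prop} \label{prop-prompt}
For every $\lambda>0$, there is a $\lambda$-prompt Markov scheme whose cells cover $I$ up to a finite set.
\end{prop}

The proof rests on the following subdivision.

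\begin{lemma} \label{lem-cut}
There is a constant $C_0$ with the following property. For each $M\ge1$, there exist $\delta>0$ and a countable family $\cR$ of disjoint open intervals, covering $I\setminus\cD$ up to a countable set, such that
\begin{itemize}
\item[(a)] each $P\in\cR$ lies in a lap of $f^M$ and satisfies $\kappa_M(P)\le1$;
\item[(b)] $\sum_{P\in\cR}|P\cap J|^{1/2}\le C_0M|J|^{1/2}$ for every interval $J$ with $|J|\le\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof, the constants $C$ do not depend on $M$.

A \emph{one-sided point} is a point of $I$ together with a side. The map $f$ sends small one-sided neighbourhoods monotonically onto one-sided neighbourhoods, so it acts on one-sided points. We give order $1$ to those not based in $\cC$. Let $z$ be one of the finitely many endpoints of laps of $f^M$, with the side that points into the lap, and let $z_j$, $j\ge0$, be its orbit. We choose a small one-sided neighbourhood $V_z$ of $z$, distinguishing two cases.

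\emph{Case 1: the orbit $z_j$ reaches a cycle along which the product $\ell$ of the orders exceeds $1$.} Let $q$ be the period and let $z_j$ belong to the cycle. Then $|f^qx-z_j|=O(|x-z_j|^\ell)$, so $f^q$ maps small one-sided neighbourhoods of $z_j$ into themselves. Hence we can choose $V_z$ to lie in a single lap of every iterate. Then $V_z\subset\cD$, and we leave $V_z$ uncovered.

\emph{Case 2: all other $z$.} Let $L$ be the product of $\max\{1,\ell(c^\pm)\}$ over all one-sided points based in $\cC$. We claim that
\begin{equation} \label{eq-L}
\ell(z_i)\ell(z_{i+1})\cdots\ell(z_{j-1})\le L\quad\text{for all } i\le j.
\end{equation}
Indeed, if a one-sided point occurs twice in the product, then the factors from the first occurrence up to just before the second have product at most $1$ and may be deleted. After finitely many deletions no point occurs twice, and~\eqref{eq-L} follows.

Put $u_j(x)=\log|f^jx-z_j|$. By (A1), if $V_z$ is small enough then
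\[
|u_{j+1}(x)-\ell(z_j)u_j(x)-e_j|\le C\quad\text{for } x\in V_z,\ j<M,
\]
where $e_j=\log|f'(z_j)|$ if $z_j\notin\cC$ and $e_j=0$ otherwise. Divide $V_z$ into the dyadic intervals $W=\{2^{-i-1}|V_z|<|x-z|<2^{-i}|V_z|\}$, $i\ge0$. On each of them $u_0$ oscillates by $\log2$. By~\eqref{eq-L}, $u_j$ oscillates by at most $CM$ for every $j<M$.

If $z_j\in\cC$, this oscillation equals $\int_{f^jW}dy/d(y)$. If $z_j\notin\cC$, the integral is at most $1$. Both statements hold once $V_z$ is small enough. Hence $\kappa_M(W)\le CM^2$. We cut each $W$ into at most $CM^2$ intervals with $\kappa_M\le1$ and put them in $\cR$.

We may assume that removing the sets $V_z$ leaves a nondegenerate compact interval in each lap. There $\kappa_M$ is finite, so we can cut these intervals into finitely many further elements of $\cR$. This proves (a).

These last elements, together with the sets $V_z$, tile $I$ up to a finite set. Let $\delta$ be smaller than the length of every tile. An interval $J$ with $|J|\le\delta$ meets at most two tiles, so it suffices to estimate the contribution to (b) of one tile $V_z$ from Case~2. All but at most two of the dyadic intervals $W$ that meet $J$ are contained in $J$, and their lengths form a geometric progression. Hence $\sum_W|W\cap J|^{1/2}\le6|J|^{1/2}$. By the Cauchy--Schwarz inequality, cutting each $W$ into $CM^2$ parts multiplies this sum by at most $CM$.
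\end{proof}

\begin{pfof}{Proposition~\ref{prop-prompt}}
Put $C_1=2D^{1/2}C_0$ and fix $M$ so large that $C_1M\le e^{\lambda M/4}$. Take $\delta$ and $\cR$ from Lemma~\ref{lem-cut}. The cells are obtained by dividing $I$ into open intervals of equal length $\delta'\le\delta/2$.

\emph{The branches.} We define inductively families $\cU_k$ of disjoint intervals that have not returned by time $kM$. Each $\omega\in\cU_k$ will lie in a lap of $f^{kM}$ and satisfy
\begin{equation} \label{eq-induct}
\kappa_{kM}(\omega)\le1,\qquad|f^{kM}\omega|\le\delta.
\end{equation}
To form $\cU_0$, cut each cell into $\lceil2D\rceil$ equal parts.

Given $\omega\in\cU_k$, pull back $\cR$ by $f^{kM}|_\omega$. Each resulting interval $\omega'$ satisfies
\[
\kappa_{(k+1)M}(\omega')=\kappa_{kM}(\omega')+\kappa_M(f^{kM}\omega')\le2.
\]
Cut it into two intervals with $\kappa_{(k+1)M}\le1$. Let $\cQ_{k+1}$ be the family of all intervals obtained in this way.

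Whenever the image under $f^{(k+1)M}$ of an element of $\cQ_{k+1}$ contains a cell, we declare the preimage of that cell to be a branch, with return time $(k+1)M$. Apart from finitely many points, what remains of the element consists of at most two intervals. Their images contain no cell, so they have length at most $2\delta'\le\delta$. These remaining intervals form $\cU_{k+1}$.

\emph{Verification of (M1)--(M3).} Let $a$ be a branch and $n=R(a)$. Then $\kappa_n(a)\le1$, $|a|\le\delta'/(2D)$ and $|Fa|=\delta'$. By Lemma~\ref{lem-dist}(a), on $a$ we have
\[
|F'|\ge\frac{\delta'}{D|a|}\ge2,\qquad A_n\le\frac D{|a|}\le\frac{D^2}{\delta'}|F'|.
\]
The first estimate is (M1). The second gives (M2), since $|(f^j)'|\le A_n$ for $j<n$. By~\eqref{eq-nonlin}, it also gives (M3) with $\eta=1$.

\emph{Promptness.} Put $s_k=\sum_{\omega\in\cQ_k}|\omega|^{1/2}$. Replacing an interval by two disjoint subintervals multiplies its contribution by at most $\sqrt2$, and this happens twice between $\cQ_k$ and $\cQ_{k+1}$. By~\eqref{eq-induct} and Lemmas~\ref{lem-dist}(a) and~\ref{lem-cut}(b), pulling back $\cR$ multiplies it by at most $D^{1/2}C_0M$. Hence
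\[
s_k\le C(C_1M)^k\le Ce^{\lambda kM/4}.
\]
Let $\omega_k(x)$ be the element of $\cQ_k$ containing $x$, when there is one. Define
\[
\xi_0(x)=\max\Bigl\{0,\ \sup_k\bigl(-\log|\omega_k(x)|-\lambda kM\bigr)\Bigr\}.
\]
A branch with return time $kM$ lies in a single element of each of $\cQ_1,\dots,\cQ_k$ and meets no element of the later families. So $\xi_0$ is constant on branches. Moreover,
\[
m(\xi_0>t)\le\sum_{k\ge1}\ \sum_{\omega\in\cQ_k,\ |\omega|<e^{-\lambda kM-t}}|\omega|
\le\sum_{k\ge1}s_ke^{-(\lambda kM+t)/2}\le Ce^{-t/2}.
\]
Finally, let $x\notin\cD$ and $1\le n\le R(x)$, and put $k=\lceil n/M\rceil$. The orbit of $x$ avoids $\cD$, so $\omega_k(x)$ exists unless $x$ belongs to a fixed countable set. By Lemma~\ref{lem-dist}(a),
\[
g_n(x)\le\log\frac{2D}{|\omega_k(x)|}\le\lambda n+\xi_0(x)+\lambda M+\log2D.
\]
Thus $\xi=\xi_0+\lambda M+\log2D$ has the required properties.
\end{pfof}

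\section{Return times for the induced map}
\label{sec-return}

In this section, $f$ is either an interval map satisfying (A1) or a local diffeomorphism, and $g$ is an arbitrary subadditive sequence. In both cases, preimages of null sets are null.

For a Markov scheme, write $R_k=\sum_{i<k}R\circ F^i$ and $\xi_k=\sum_{i<k}\xi\circ F^i$. A \emph{$k$-cylinder} is a nonempty set $\bigcap_{i<k}F^{-i}a_i$, where the $a_i$ are branches. By (M1) and (M3), $F^k$ maps each $k$-cylinder $\omega$ onto a cell with uniformly bounded distortion. Hence
\begin{equation} \label{eq-GM}
C^{-1}m(\omega)m(E)\le m(\omega\cap F^{-k}E)\le Cm(\omega)m(E)\quad\text{for measurable } E\subset F^k\omega.
\end{equation}
If the scheme is $\lambda$-prompt, subadditivity gives
\begin{equation} \label{eq-chain}
g_n\le\lambda n+\xi_{k+1}\quad\text{whenever } R_k\le n\le R_{k+1}.
\end{equation}

\begin{prop} \label{prop-young}
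Suppose that there is a $\lambda$-prompt Markov scheme whose cells cover $X$ up to a null set. Then there are finitely many $\lambda$-prompt Young schemes such that almost every $x$ with $\limsup g_n(x)/n>\lambda$ has an iterate in one of their bases.
\end{prop}

\begin{prop} \label{prop-tail}
For a $\lambda$-prompt Young scheme with base $Y$, there exist $C,c>0$ such that
\[
n\,m(R>n)\le Cm\bigl(y\in Y:g_n(y)\le2\lambda n\bigr)+Ce^{-cn}\quad\text{for all } n\ge1.
\]
\end{prop}

\begin{pfof}{Proposition~\ref{prop-young}}
Draw an arrow from a cell $G$ to a cell $G'$ if some branch in $G$ is mapped onto $G'$. Call a cell \emph{leaky} if $R=\infty$ on a subset of positive measure. Consider the minimal nonempty sets of cells that are closed under arrows. In each such set that contains no leaky cell, mark one cell. Every cell leads along arrows to a leaky cell or to a marked cell.

Let $N(x)$ be the least $k\ge1$ such that $F^kx$ is undefined or lies in a marked cell. There exists $k_0$ such that $N\le k_0$ on a subset of positive measure of each cell. Applying~\eqref{eq-GM} repeatedly, we obtain $m(N>k)\le Ce^{-ck}$. So almost every $x$ either enters a marked cell or satisfies $R(F^kx)=\infty$ for some $k$. In the latter case, $\limsup g_n(x)/n\le\lambda$ by~\eqref{eq-chain}.

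Let $Y$ be a marked cell. Almost everywhere on $Y$, $N$ is the first return time to $Y$. The map $F^N$ has full branches covering $Y$ up to a null set, has return time $R_N$, and satisfies (M1)--(M3). The function $\xi_N$ is constant on these branches, and $g_n\le\lambda n+\xi_N$ for $n\le R_N$ by~\eqref{eq-chain}.

Choose $c'>0$ with $\int e^{c'\xi}\,dm<\infty$. Since $\xi_k$ is constant on $k$-cylinders, \eqref{eq-GM} gives $\int_Ye^{c'\xi_k}\,dm\le C^k$. Hence
\[
m(y\in Y:\xi_N(y)>t)\le m(N>k)+C^ke^{-c't}.
\]
With $k=\lfloor\epsilon t\rfloor$ and $\epsilon$ small, this is exponentially small in $t$. Thus $F^N$ defines a $\lambda$-prompt scheme with the single cell $Y$. We rename its data $F$, $R$, $\xi$.

As $F$ has full branches, it preserves an ergodic probability measure $\nu$ with density bounded away from $0$ and $\infty$. Suppose that $\int R\,d\nu=\infty$. For almost every $y\in Y$, the integer $k=k(n)$ with $R_k\le n<R_{k+1}$ is then $o(n)$, while $\xi_{k+1}=O(k+1)$ by the ergodic theorem. By~\eqref{eq-chain}, $\limsup g_n(y)/n\le\lambda$. By subadditivity, the same holds for almost every point that enters $Y$. So we may discard such cells, and the remaining marked cells are the bases of the required Young schemes.
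\end{pfof}

\begin{pfof}{Proposition~\ref{prop-tail}}
Fix $n$ and define
\[
B_k=\{R_k\le n,\ \xi_k\le\lambda n/2\},\qquad H=\{R>n,\ \xi\le\lambda n/2\}.
\]
Since $R$ and $\xi$ are $\nu$-integrable, Markov's inequality gives $\epsilon>0$, independent of $n$, such that $\nu(B_k)\ge\frac12$ for $0\le k\le\epsilon n$. The set $B_k$ is a union of $k$-cylinders, so by~\eqref{eq-GM}
\[
m(B_k\cap F^{-k}H)\ge C^{-1}m(H)\quad\text{for } 0\le k\le\epsilon n.
\]
On $B_k\cap F^{-k}H$ we have $R_k\le n<R_{k+1}$. Hence these sets are pairwise disjoint, and by~\eqref{eq-chain} they are contained in $\{g_n\le2\lambda n\}$. Summing over $k$,
\[
\epsilon n\,m(H)\le Cm(y\in Y:g_n(y)\le2\lambda n).
\]
Since $m(R>n)\le m(H)+Ce^{-cn}$, the result follows.
\end{pfof}

\section{Invariant measures for the original map}
\label{sec-orig}

We return to interval maps satisfying (A1), with $g$ as in~\eqref{eq-g}.

\begin{lemma} \label{lem-exp}
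If $\mu$ has a Young scheme with base $Y$, then $\chi^+(y)=h(\mu)>0$ for almost every $y\in Y$. In particular, $m(Y\cap\cD)=0$. At most $\#\cC-2$ measures have Young schemes.
\end{lemma}

\begin{proof}
For almost every $y\in Y$, we have $R_k/k\to\bar R$ and $|(F^k)'|\ge2^k$, so $\chi^+(y)>0$. Since $m\le C\mu$ on $Y$, Lemma~\ref{lem-laps} gives $\chi^+(y)\le h(\mu)$. The $k$-cylinder containing $y$ lies in $Z_{R_k}(y)$, so $|Z_{R_k}(y)|\ge C^{-1}|(F^k)'(y)|^{-1}$. By Lemma~\ref{lem-laps}(b), $\chi^+(y)\ge h(\mu)$.

Since $m(Y\cap\cD)=0$, there is a least $n\ge0$ such that $f^nY$ meets $\cC$. Then $f^n$ is a diffeomorphism from $Y$ onto an open interval containing a point $c\in\cC\setminus\{0,1\}$. So almost every point near $c$ lies in the basin of $\mu$. Distinct measures have disjoint basins and therefore give distinct points $c$.
\end{proof}

\begin{pfof}{Theorem~\ref{thm-acip}}
Almost every $x$ with $\chi^+(x)>0$ lies outside $\cD$, and then $\limsup g_n(x)/n\ge\chi^+(x)$ by~\eqref{eq-gbound}. Apply Propositions~\ref{prop-prompt} and~\ref{prop-young} with $\lambda=1,\frac12,\frac13,\dots$. It follows that almost every such $x$ has an iterate in the base of a Young scheme. We may assume that this iterate lies in the basin of the corresponding measure $\mu$ and satisfies the conclusion of Lemma~\ref{lem-exp}. Then $x$ lies in the basin of $\mu$ and $\chi^+(x)=h(\mu)>0$.

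Now let $\mu$ be any ergodic acip with $h(\mu)>0$. By Lemma~\ref{lem-laps}(b) and~\eqref{eq-gbound}, $\limsup g_n/n\ge h(\mu)$ holds $\mu$-almost everywhere. Applying the same two propositions and comparing basins, we obtain:
\begin{equation} \label{eq-every}
\text{$\mu$ has a $\lambda$-prompt Young scheme for every $\lambda\in(0,h(\mu))$.}
\end{equation}
The remaining assertions follow from Lemma~\ref{lem-exp}.
\end{pfof}

\begin{pfof}{Theorem~\ref{thm-tail}}
Almost every $x\in U$ lies outside $\Gamma_n(\lambda)$ for infinitely many $n$, and so $\chi^+(x)\ge\lambda$. The first assertion now follows from Theorem~\ref{thm-acip}.

Apply Propositions~\ref{prop-prompt} and~\ref{prop-young} with $\lambda/3$ in place of $\lambda$. Take a typical point $x$ in the interior of $U$ that lies in the basin of $\mu_i$. It has an iterate $y$ in the base $Y$ of a $(\lambda/3)$-prompt Young scheme, whose measure must be $\mu_i$. The cylinders containing $y$ shrink to $y$. Pulling back a small one to a neighbourhood of $x$, we obtain an interval $U'\subset U$ and an integer $k$ such that $f^k:U'\to Y$ is a diffeomorphism and $|(f^j)'|\le C$ on $U'$ for all $j\le k$.

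Let $x'\in U'$ satisfy $f^kx'\notin\cD$ and $g_n(f^kx')\le2\lambda n/3$. By~\eqref{eq-gbound}, $|(f^j)'(x')|\le Ce^{2\lambda n/3}$ for all $j\le n$. For large $n$, this implies $x'\in\Gamma_n(\lambda)$. Since $m(Y\cap\cD)=0$, we conclude that
\[
m(y\in Y:g_n(y)\le2\lambda n/3)\le Cm(U\cap\Gamma_n(\lambda))
\]
for all large $n$. Proposition~\ref{prop-tail} completes the proof.
\end{pfof}

\section{Decay of correlations}
\label{sec-decay}

We now prove Theorem~\ref{thm-decay}. Write $r(n)=n^{-\beta}$ in the polynomial case. In the other case write $r(n)=e^{-cn^\theta}$, where $c>0$ may decrease from line to line. The implication (a)$\Rightarrow$(b) is contained in Theorem~\ref{thm-tail}.

\subsection{From return times to expansion and mixing}
\label{sec-forward}

Assume (b). By~\eqref{eq-GM}, the conditional probability that $R\circ F^i>t$, given the earlier return times, is at most $Cm(R>t)$. Hence $R_k$ is stochastically dominated by a sum of $k$ independent random variables with tail $\min\{1,Cm(R>t)\}$. The probability that such a sum exceeds twice its mean is $O(r(k))$; see~\cite{Nagaev79}. So for small $\epsilon>0$,
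\begin{equation} \label{eq-LD}
m(R_{\lfloor\epsilon n\rfloor}>n/2)=O(r(n)).
\end{equation}

\begin{pfof}{(b)$\Rightarrow$(a)}
Take $U=Y$ and $\lambda<\epsilon\log2$. Since $|(F^k)'|\ge2^k$, we have $Y\cap\Gamma_n(\lambda)\subset\{R_{\lfloor\epsilon n\rfloor}>n\}$ up to a null set, for large $n$. Now use~\eqref{eq-LD}.
\end{pfof}

Let $p$ be the greatest common divisor of the return times and put $T=f^p$. Then $F$ is a Young scheme for $T$ with return time $R/p$. Form the tower $\Delta=\{(y,l):0\le l<R(y)/p\}$ with its map $\hat T$, its invariant probability measure $\hat\mu$, and the projection $\pi(y,l)=T^ly$. The measure $\pi_*\hat\mu$ is $T$-invariant and absolutely continuous with respect to $\mu$. Since $\mu$ is mixing, $\pi_*\hat\mu=\mu$.

We use the following theorem of Young~\cite{Young99}; for the stretched exponential rate with the same $\theta$, see~\cite{Gouezel06}. \emph{If $u:\Delta\to\mathbb R$ is Lipschitz for a symbolic metric on $\Delta$, then}
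\begin{equation} \label{eq-Young}
\Bigl\|\hat T^n_*(u\hat\mu)-\Bigl(\int u\,d\hat\mu\Bigr)\hat\mu\Bigr\|\le C\|u\|_{\rm Lip}\,r(n).
\end{equation}

\begin{pfof}{(b)$\Rightarrow$(d)}
If $v$ is H\"older, then $v\circ\pi$ is Lipschitz for a symbolic metric by (M1) and (M2). So~\eqref{eq-Young} gives (d) at times divisible by $p$. Applying this to $w\circ f^j$, $0\le j<p$, gives it at all times.
\end{pfof}

\begin{pfof}{(b)$\Rightarrow$(c)}
The sum defining $b(n)$ can only increase if we refine the partition or push forward fewer times. So it suffices to consider laps of $f^{pk}$, pushed forward by $T^{k+n}$.

For $(y,l)\in\Delta$, let $t=R_j(y)/p-l$ be the first time $t\ge k$ at which the orbit visits the base. Let $\omega$ be the $j$-cylinder containing $y$. The sets $E=\omega\times\{l\}$ partition $\Delta$, and each $\pi E$ lies in a single lap of $f^{pk}$. The map $\hat T^t$ sends $\hat\mu|_E/\hat\mu(E)$ to a probability measure on the base whose density has uniformly bounded H\"older norm. By~\eqref{eq-Young}, the sets $E$ with $t\le k+n/2$ contribute $O(r(n))$ in total. By invariance of $\hat\mu$, the other sets have total measure at most $C\sum_{j>n/2}m(R>j)=O(r(n))$. Both bounds are uniform in $k$.
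\end{pfof}

\begin{pfof}{(d) for observables of bounded variation}
First we show that
\begin{equation} \label{eq-maxlap}
\max_{Z\in\cP_n}\mu(Z)=O(r(n)).
\end{equation}
Let $k=\lfloor\epsilon n\rfloor$ and $Z'\in\cP_{\lfloor n/2\rfloor}$. For $j\le n/2$, the map $f^j$ is injective on $Z'$, so $m(Z'\cap\{R_k=j\})\le2^{-k}$. By~\eqref{eq-LD}, $m(Y\cap Z')\le Cr(n)+n2^{-k}=O(r(n))$.

Now let $Z\in\cP_n$. By~\eqref{eq-mu},
\[
\mu(Z)=\bar R^{-1}\sum_a\sum_{l<R(a)}\nu(a\cap f^{-l}Z).
\]
The branches with $R(a)>n/2$ contribute $O(r(n))$. For the others, $F(a\cap f^{-l}Z)$ lies in a single lap $Z'$ as above, so $\nu(a\cap f^{-l}Z)\le C\nu(a)r(n)$ by~\eqref{eq-GM}. This proves~\eqref{eq-maxlap}.

Let $v$ have bounded variation and let $v_n$ be its conditional expectation on $\cP_n$ with respect to $\mu$. Then $\int|v-v_n|\,d\mu\le\var(v)\max_{Z\in\cP_n}\mu(Z)$. Also $|\rho_{v_n,w}(n')|\le|v|_\infty|w|_\infty b(n)$ for all $n'\ge2n$. The result follows from (c) and~\eqref{eq-maxlap}.
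\end{pfof}

\subsection{From mixing to return times}

Here $r(n)=n^{-\beta}$. Let $q_n(\epsilon)$ be the total $\mu$-measure of the laps $Z\in\cP_n$ with $\mu(Z)\ge e^{-\epsilon n}$. By Lemma~\ref{lem-laps}(b), $q_n(\epsilon)\to0$ if $\epsilon<h(\mu)$.

\begin{lemma} \label{lem-SMB}
If $b(n)=O(n^{-\beta})$ and $0<\epsilon<h(\mu)/256$, then $q_n(\epsilon)=O(n^{-\beta})$.
\end{lemma}

\begin{proof}
Let $1\le s\le n/2$ and put $k=\lfloor n/(2s)\rfloor$, so that $ks\ge n/4$. We claim that, for every $\epsilon>0$,
\begin{equation} \label{eq-q}
q_n(\epsilon)\le2^sq_k(16\epsilon)^{s/2}+e^{-\epsilon n}+s\,b(k).
\end{equation}
Consider the random word $(Z_k(f^{2ik}x))_{0\le i<s}\in(\cP_k)^s$, where $x$ has law $\mu$. By the definition of $b(k)$ and induction on $s$, its law is within $s\,b(k)$ of the product law in total variation. The word is determined by $Z_n(x)$. So on the laps counted by $q_n(\epsilon)$, it takes at most $e^{\epsilon n}$ values.

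We estimate the product measure of this set of values. Call a letter $Z\in\cP_k$ \emph{heavy} if $\mu(Z)\ge e^{-16\epsilon k}$. The words with at least $s/2$ heavy letters have product measure at most $2^sq_k(16\epsilon)^{s/2}$ in total. Every other word has product measure at most $e^{-8\epsilon ks}\le e^{-2\epsilon n}$. This proves~\eqref{eq-q}.

Apply~\eqref{eq-q} with $16\epsilon$ in place of $\epsilon$ and with $s=\lceil(\log n)^2\rceil$. For large $n$ we have $q_k(256\epsilon)\le\frac1{16}$, so
\[
q_n(16\epsilon)\le2^{-s}+e^{-16\epsilon n}+s\,b(k)=O(n^{-\beta/2}).
\]
A second application of~\eqref{eq-q}, with $s=4$, gives $q_n(\epsilon)=O(n^{-\beta})$.
\end{proof}

\begin{pfof}{(c)$\Rightarrow$(b)}
Take $\epsilon$ as in Lemma~\ref{lem-SMB}. By~\eqref{eq-every}, $\mu$ has an $(\epsilon/4)$-prompt Young scheme with some base $Y$. By~\eqref{eq-gbound}, almost every $y\in Y$ with $g_n(y)\le\epsilon n/2$ lies in a lap of $f^n$ of length at least $D^{-1}e^{-\epsilon n/2}$. There are at most $De^{\epsilon n/2}$ such laps, so their total $\mu$-measure is at most
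\[
q_n(\epsilon)+De^{-\epsilon n/2}=O(n^{-\beta}).
\]
Since $m\le C\mu$ on $Y$, Proposition~\ref{prop-tail} gives $m(R>n)=O(n^{-\beta-1})$.
\end{pfof}

For the last implication we use a theorem of Melbourne~\cite[Theorem~1.2]{M09}. \emph{If $v$ is bounded and $|\rho_{v,w}(n)|\le C_v|w|_\infty n^{-\beta}$ for all $w\in L^\infty$, then for every $t<\int v\,d\mu$,}
\begin{equation} \label{eq-M}
\mu\Bigl(\sum_{j<n}v\circ f^j\le tn\Bigr)=O(n^{-\beta}).
\end{equation}

\begin{pfof}{(d)$\Rightarrow$(a) when there are no critical points}
In this case $\log|f'|$ is bounded below. By the ergodic theorem and Lemma~\ref{lem-exp}, $\int\log|f'|\,d\mu=h(\mu)>0$. Off $\cC$, the function $\log|f'|$ is an increasing limit of Lipschitz functions on $I$. So there is a Lipschitz function $v\le\log|f'|$ with $\int v\,d\mu>0$. By~\eqref{eq-M}, $\mu(\Gamma_n(\lambda))=O(n^{-\beta})$ for $0<\lambda<\int v\,d\mu$. Now take $U$ to be the base of any Young scheme for $\mu$.
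\end{pfof}

This completes the proof of Theorem~\ref{thm-decay}.

\section{Local diffeomorphisms}
\label{sec-manifold}

Let $f:X\to X$ be as in Theorem~\ref{thm-manifold}. In view of Section~\ref{sec-return}, the main task is to prove the analogue of Proposition~\ref{prop-prompt}. We use the hyperbolic times of~\cite{ABV00}. The selection of branches, and the count of the ways in which a return can be obstructed, follow ideas of Gou\"ezel~\cite{Gouezel06}.

\begin{prop} \label{prop-prompt2}
For every $\lambda>0$, there is a Markov scheme that is $\lambda$-prompt for $g_n=S_n$ and whose cells cover $X$ up to a null set.
\end{prop}

\begin{proof}
\emph{The cells.} For each small $\delta$, take a smooth triangulation of $X$ whose simplices have diameter at most $\delta/10$, size comparable to $\delta$ and uniformly bounded shape. Iterated standard subdivisions of a fixed triangulation have these properties~\cite{Whitney57}. The cells are the open simplices of top dimension.

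For each cell $G$, let $\check G\subset\hat G$ be the open balls of radii $\delta/4$ and $\delta/2$ about some point of $G$. Let $\Sigma$ be the union of the boundaries of the cells, and put $\Sigma(t)=\{x:\dist(x,\Sigma)\le t\delta\}$. There exists $C_2\ge1$, independent of $\delta$, such that each point lies in at most $C_2$ of the balls $\hat G$, and
\begin{equation} \label{eq-collar}
m(\hat G\cap\Sigma(t))\le C_2\,t\,m(\hat G)\quad\text{for all } t>0.
\end{equation}

Put $B=\max\{\lambda,|\psi|_\infty\}$ and $\zeta=\lambda/(2B)$. Fix $M$ so large that $\sigma=e^{-\lambda M/4}$ satisfies
\[
\sigma\le\tfrac14,\qquad12C_2^2\sigma^\zeta\le\tfrac12,
\]
and put $T=f^M$. Since $T$ is a covering map, all inverse branches of its iterates are defined on each ball $\hat G$. An inverse branch $\varphi$ of $T^k$ on $\hat G$, $k\ge0$, is called a \emph{contraction of time $k$} if $\|D(T^i\circ\varphi)\|\le\sigma^{k-i}$ on $\hat G$ for all $0\le i\le k$.

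We now fix $\delta$ so small that the balls $\hat G$ are convex, that $S_M$ oscillates by at most $\lambda M/4$ on sets of diameter at most $e^{BM}\delta$, and that the Jacobian of every contraction varies by a factor at most $2$. The last requirement can be met because $\log|\det DT|$ is H\"older.

Call $k\ge1$ a \emph{hyperbolic time} for $x$ if $S_{(k-i)M}(T^ix)\ge\lambda M(k-i)/2$ for all $0\le i<k$. If $k$ is a hyperbolic time and $T^kx\in G$, then the inverse branch $\varphi$ on $\hat G$ that sends $T^kx$ to $x$ is a contraction. Indeed, if the required bound holds for all indices greater than $i$, then $T^l\varphi(\hat G)$ has diameter at most $e^{BM}\delta$ for $i\le l\le k$. The bound for $i$ then follows from $\|DT^{-1}\|\le e^{-S_M}$. By Pliss' lemma (see~\cite{ABV00}), if $S_{kM}(x)\ge\lambda kM$ then $x$ has at least $\zeta k$ hyperbolic times in $[1,k]$.

\emph{The branches.} A \emph{candidate} of time $k\ge1$ is a set $\varphi(G)$, where $\varphi$ is a contraction of time $k$ on $\hat G$. Candidates of the same time are disjoint. Inductively in $k$, we declare a candidate to be a branch, with return time $kM$, if it lies in a cell and is disjoint from all earlier branches. Conditions (M1)--(M3) follow from the definition of a contraction. We claim that
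\begin{equation} \label{eq-claim}
m(R>kM,\ S_{kM}\ge\lambda kM)\le2^{-k}m(X)\quad\text{for all } k\ge0.
\end{equation}

For $0\le i<j$, let $E(i,j)$ be the union of the sets $\varphi(\check G\cap\Sigma(\sigma^{j-i}))$ over all cells $G$ and all contractions $\varphi$ of time $i$ on $\hat G$. Suppose that $R(x)>kM$, that the orbit of $x$ avoids $\Sigma$, and that $j\le k$ is a hyperbolic time for $x$. Then $x$ lies in a candidate $V$ of time $j$ that is not a branch. If $V$ meets $\Sigma$, then $x\in E(0,j)$. Otherwise $V$ meets a branch $\varphi(G)$ of some time $i<j$. This branch does not contain $x$, so the connected set $V$ meets $\varphi(\partial G)$. The set $T^iV$ has diameter at most $\sigma^{j-i}\delta/10$, so it lies in $\check G\cap\Sigma(\sigma^{j-i})$. By connectedness, $V\subset\varphi(\check G)$. In both cases, $x\in E(i,j)$ for some $i<j$.

Apply this to the largest hyperbolic time $j\le k$, then to the largest hyperbolic time not exceeding the resulting $i$, and so on. We find that almost every point of the set in~\eqref{eq-claim} lies in $\bigcap_{l=1}^sE(i_l,j_l)$ for some sequence
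\[
0\le i_1<j_1\le i_2<\dots<j_s\le k\quad\text{with}\quad\sum_l(j_l-i_l)\ge\zeta k.
\]
There are at most $3^k$ such sequences. Fix one and put $t_l=\sigma^{j_l-i_l}$.

Let $\cF_1$ consist of all contractions of time $i_1$. Let $\cF_{l+1}$ consist of the contractions $\varphi'$ of time $i_{l+1}$ whose image $\varphi'(\hat G')$ meets $\varphi(\check G\cap\Sigma(t_l))$ for some $\varphi\in\cF_l$. In that case $T^{i_l}\varphi'(\hat G')$ has diameter at most $t_l\delta\le\delta/4$, and so
\[
\varphi'(\hat G')\subset\varphi(\hat G\cap\Sigma(2t_l)).
\]
Put $v_l=\sum_{\varphi\in\cF_l}m(\varphi\hat G)$. The images of the contractions of a given time cover each point at most $C_2$ times. By~\eqref{eq-collar} and the bound on Jacobians,
\[
v_1\le C_2m(X),\qquad v_{l+1}\le4C_2^2t_lv_l,\qquad m\Bigl(\bigcap_lE(i_l,j_l)\Bigr)\le2C_2t_sv_s.
\]
So the intersection has measure at most $(4C_2^2\sigma^\zeta)^km(X)$. Summing over the sequences proves~\eqref{eq-claim}.

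\emph{Promptness.} Put $\xi_0=\sup_{0\le n\le R}(S_n-\lambda n)$. Suppose that $\xi_0(x)>t\ge BM$. Choose $n\le R(x)$ with $S_n(x)>\lambda n+t$, and choose $k$ with $kM<n\le(k+1)M$. Then $x$ lies in the set in~\eqref{eq-claim}, and $k+1>t/(BM)$. Hence $m(\xi_0>t)\le C2^{-t/(BM)}$. Since $\psi$ is H\"older, the oscillation of $\xi_0$ on a branch is uniformly bounded. We obtain $\xi$ by replacing $\xi_0$ on each branch by its supremum there.
\end{proof}

\begin{pfof}{Theorem~\ref{thm-manifold}}
(a) The hypothesis implies that $\limsup S_n/n\ge\lambda$ almost everywhere. Apply Propositions~\ref{prop-prompt2}, \ref{prop-young} and~\ref{prop-tail} with $\lambda/2$ in place of $\lambda$.

(b) The proof of (b)$\Rightarrow$(d) in \S\ref{sec-forward} applies unchanged and gives the ``if'' part. Conversely, assume (d). Since all Lyapunov exponents are positive, there exists $N$ with $\int\log\|(Df^N)^{-1}\|\,d\mu<0$. Mixing and property (d) pass to $f^N$. A Young scheme for $(f^N,\mu)$ is also one for $(f,\mu)$, with the return time multiplied by $N$. So we may assume that $\int\psi\,d\mu>0$.

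Choose $\lambda>0$ with $2\lambda<\int\psi\,d\mu$. For $\mu$-almost every $x$, we have $S_n(x)/n\to\int\psi\,d\mu>\lambda$. By Propositions~\ref{prop-prompt2} and~\ref{prop-young}, $\mu$ has a $\lambda$-prompt Young scheme. Since $\psi$ is H\"older, \eqref{eq-M} gives $\mu(S_n\le2\lambda n)=O(n^{-\beta})$. Since $m\le C\mu$ on the base, Proposition~\ref{prop-tail} gives $m(R>n)=O(n^{-\beta-1})$.
\end{pfof}

\end{document}
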